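\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[letterpaper, portrait, margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Flows}{\mathcal{A}}
\newcommand{\Diffs}{\mathcal{D}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dv}{div}

\title{On Smooth Rigidity of Generic Anosov Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study when a topological conjugacy between two $C^\infty$ Anosov systems must be smooth. We show that, in every dimension, a generic transitive Anosov flow is determined up to $C^\infty$ conjugacy by its marked length spectrum, and that an open and dense set of transitive Anosov diffeomorphisms is determined up to $C^\infty$ conjugacy by the multipliers of periodic orbits. Both results also hold for volume-preserving systems. We assume no bunching, no dominated splitting, and no proximity to an algebraic model, and the second system need not be generic.
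\end{abstract}

\section{Introduction}

A flow on a closed manifold is \emph{Anosov} if the tangent bundle splits into the flow direction and two invariant bundles $E^s$ and $E^u$, the first contracted and the second expanded exponentially. Anosov diffeomorphisms are defined in the same way, without the flow direction. A \emph{conjugacy} between two such systems is a homeomorphism that intertwines them; for flows, it is required to preserve time. The \emph{multipliers} of a periodic orbit are the eigenvalues of the derivative of its first return map. In this paper, manifolds are connected, and all dynamical systems are $C^\infty$.

The \emph{marked length spectrum} of a flow assigns to each periodic orbit its period. Two transitive Anosov flows related by an orbit equivalence that preserves periods are conjugate \cite[Theorem 19.2.9]{KH}. Marked length spectrum rigidity for Anosov flows is therefore the question of whether a conjugacy must be smooth. The corresponding question for diffeomorphisms, \emph{periodic data rigidity}, is whether a conjugacy that preserves multipliers must be smooth.

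Both questions have negative answers in general. Suspensions with a constant roof give counterexamples to the first, and de la Llave's examples on the four-torus give counterexamples to the second \cite{dlL}. These examples are very special, and the problem is to decide whether rigidity is typical. Positive results are known in the following cases:
\begin{itemize}
    \item Periodic data rigidity holds for surface diffeomorphisms and three-dimensional flows \cite{dlLM,dlL}. In higher dimensions, it holds near suitable irreducible toral automorphisms \cite{GKS}, for certain diffeomorphisms of codimension one \cite{GRH3}, and for some symplectomorphisms \cite{GRH5}. Gogolev and Leguil proved deformation and local rigidity for generic diffeomorphisms near de la Llave's examples \cite{GL}.
    \item Conjugacies between three-dimensional volume-preserving flows are smooth, except for constant roof suspensions \cite{FO,GRH1}. For three-dimensional dissipative flows, apart from exceptional cases, a conjugacy is smooth or exchanges the two SRB measures \cite{GLRH}.
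    \item In higher dimensions, conjugacies are known to be differentiable for an open and dense set of volume-preserving flows of codimension one \cite{GRH2}, and for contact flows under bunching conditions \cite{GRH4,GRH5}. A local result for five-dimensional flows with a splitting into line bundles is outlined in \cite[Appendix A]{GL}.
\end{itemize}
Each of these results restricts the dimension, the expansion rates, or the algebraic model. We remove these restrictions for generic systems.

Fix a closed manifold $M$. Let $\Flows$ be the space of transitive Anosov vector fields on $M$, and let $\Flows_\vol$ consist of those that preserve some smooth volume. Let $\Diffs$ be the space of transitive Anosov diffeomorphisms of $M$, and let $\Diffs_\vol$ consist of those that preserve a fixed smooth volume. All spaces carry the $C^\infty$ topology. By the Liv\v{s}ic theorem, $\Flows_\vol$ is the closed subset of $\Flows$ on which the multipliers of every periodic orbit have product $\pm1$. Thus all four spaces are Polish.

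We write $d_s = \dim E^s$ and $d_u = \dim E^u$. For a periodic orbit, we let $\mu_1,\dots,\mu_{d_s}$ be the multipliers inside the unit circle and $\lambda_1,\dots,\lambda_{d_u}$ be the \emph{inverses} of the multipliers outside it. We call these numbers the \emph{stable} and \emph{unstable rates}. They all have modulus less than $1$.

\begin{definition} \label{def:nonres}
A flow in $\Flows$ is \emph{non-resonant} if no periodic orbit has a relation $\mu^a\lambda^b = 1$ with $(a,b) \in \Z^{d_s+d_u} \setminus \{0\}$. A flow in $\Flows_\vol$ is \emph{non-resonant} if every such relation is a multiple of $(1,\dots,1,-1,\dots,-1)$, where the entries $1$ are in the stable positions.
\end{definition}

A perturbation near a periodic orbit can change the derivative of its return map arbitrarily, subject only to the determinant condition in the volume-preserving case \cite{Robinson}. Non-resonant flows are therefore residual in both spaces. Our main results are the following.

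\begin{theorem} \label{th:flows}
There is a residual set of flows $X \in \Flows$ such that every conjugacy from $X$ to an Anosov flow is a $C^\infty$ diffeomorphism. There is also a residual set of flows $X \in \Flows_\vol$ such that every conjugacy from $X$ to a volume-preserving Anosov flow is a $C^\infty$ diffeomorphism.

Moreover, if $X$ is any non-resonant flow in one of these spaces, then the corresponding conclusion holds for the time change $X/\varrho$ for a residual set of positive functions $\varrho \in C^\infty(M)$.
\end{theorem}

\begin{theorem} \label{th:diffeos}
In each of $\Diffs$ and $\Diffs_\vol$, there is an open and dense set of diffeomorphisms $f$ with the following property. If $h$ is a conjugacy from $f$ to an Anosov diffeomorphism, and corresponding periodic orbits have the same multipliers, then $h$ is a $C^\infty$ diffeomorphism.
\end{theorem}

The proofs have five steps. In Section \ref{sec:normal}, we describe a long passage near a periodic orbit by two contractions on spaces of jets, which we put in normal form. In Section \ref{sec:series}, we expand the duration of a passage in an asymptotic series. In Section \ref{sec:generic}, we show that the coefficients of this series are conjugacy invariants and that they are generically nondegenerate. In Section \ref{sec:propagate}, we show that a conjugacy which is smooth on one unstable leaf is smooth on all of them. In Section \ref{sec:recover}, we recover from the coefficients first the multipliers and then the linearizing coordinates on the leaves of a periodic point.

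The approach comes from Osterman's work on dispersing billiards \cite{Osterman}, which builds on \cite{BDKL,DKL}. Periodic orbits that make one homoclinic excursion determine only part of the dynamics near the homoclinic orbit. Osterman used orbits with two excursions, so that the two ends of a passage vary independently, and read off the missing jets from the asymptotic series of their lengths. We use this idea with the two ends ranging over all nearby stable and unstable leaves. The coefficients of the series then become functions on the invariant manifolds of the periodic orbit.

Asymptotics of periods were applied to Anosov systems in \cite{GRH1,GLRH,GL,Gogolev}. Our jets of leaves are higher-order versions of the templates of Tsujii and Zhang \cite{TZ}. The plan of finding functions on leaves that are matched by the conjugacy is due to Gogolev and Rodriguez Hertz \cite{GRH2}. Their matching functions require differentiable holonomies, whereas the functions we extract are smooth even when the holonomies are only H\"older.

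\section{Passages in Normal Form} \label{sec:normal}

We use the following normal form for contractions.

\begin{theorem}[Sternberg \cite{Sternberg}] \label{th:Sternberg}
Let $\Gamma$ be a germ of a $C^\infty$ diffeomorphism of $\R^n$ at a fixed point, with eigenvalues $\nu_1,\dots,\nu_n$ of modulus less than $1$. There is a $C^\infty$ chart $w = (w_1,\dots,w_n)$, with complex conjugate components for conjugate eigenvalues, in which $\Gamma$ is a polynomial automorphism and each $w_e \circ \Gamma$ is a linear combination of monomials $w^k$ with $\nu^k = \nu_e$.
\end{theorem}

We say that a polynomial has \emph{weight} $\nu$ if all of its monomials $w^k$ satisfy $\nu_1^{k_1}\cdots\nu_n^{k_n} = \nu$. These polynomials form a finite-dimensional space, on which composition with $\Gamma$ has $\nu$ as its only eigenvalue. This has two consequences:
\begin{enumerate}[label=(N\arabic*)]
    \item If $q$ has weight $\nu$, then $\nu^{-m} q \circ \Gamma^m$ is a polynomial in $m$ and $w$, of weight $\nu$ in $w$.
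    \item A smooth function $q$ with $q \circ \Gamma = \nu q$ is a polynomial of weight $\nu$.
\end{enumerate}
For (N2), the equation forces the Taylor series of $q$ to have weight $\nu$. The flat remainder satisfies the same equation, and so it vanishes by iteration.

In this section and the next, $F$ is a diffeomorphism defined near a hyperbolic fixed point $0 \in \R^{d_s} \times \R^{d_u}$, and $r$ is a smooth function with $r(0)=0$. We choose coordinates $(s,u)$ in which the local invariant manifolds are $W^s = \{u=0\}$ and $W^u = \{s=0\}$.

Let $S$ be the set of products $\mu^a\lambda^b$ of the rates of $F$, where $(a,b) \neq 0$ has nonnegative entries. We call $(a,b)$ a \emph{representation} of this product. A rate is \emph{isolated} if it has only one representation.

If $\mu_i$ has no other representation with $b=0$, then Theorem \ref{th:Sternberg} gives a smooth function $s_i$ on $W^s$ with
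\begin{equation} \label{Koenigs}
    s_i \circ F = \mu_i s_i, \qquad ds_i(0) \neq 0.
\end{equation}
If this holds for every $i$, then $(s_1,\dots,s_{d_s})$ is a chart on $W^s$.

\begin{definition}
An \emph{exit datum} $\beta = (D_\beta,\tau_\beta)$ is a germ of a $d_s$-dimensional submanifold $D_\beta$ that meets $W^u$ transversally at a point $x(\beta)$, together with a germ of a smooth function $\tau_\beta$ on $D_\beta$. An \emph{entry datum} $\alpha = (D_\alpha,\tau_\alpha)$ is defined in the same way, with $D_\alpha$ of dimension $d_u$ meeting $W^s$ transversally at $y(\alpha)$.

For large $N$, there is a unique orbit segment $z,\dots,F^N z$ near $0$ that goes from $D_\alpha$ to $D_\beta$. Its \emph{passage time} is
\begin{equation} \label{T-def}
    T_N(\alpha,\beta) = \tau_\alpha(z) + \sum_{k=0}^{N-1} r(F^k z) + \tau_\beta(F^N z).
\end{equation}
\end{definition}

We pull exit data back and push entry data forward by
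$$ \Gamma\beta = (F^{-1}D_\beta,\ r + \tau_\beta \circ F), \qquad \Gamma'\alpha = (FD_\alpha,\ (\tau_\alpha + r) \circ F^{-1}). $$
Then
\begin{equation} \label{middle}
    T_{m+n}(\alpha,\beta) = T_0(\Gamma'^n\alpha, \Gamma^m\beta),
\end{equation}
where $T_0$ is the value of the sum of the two functions at the intersection of the two disks. The maps $\Gamma$ and $\Gamma'$ fix
$$ \beta_* = (W^s,\tau^s), \quad \tau^s = \sum_{k \geq 0} r \circ F^k, \qquad\qquad \alpha_* = (W^u,\tau^u), \quad \tau^u = \sum_{k \geq 1} r \circ F^{-k}. $$
We always choose the additive constants in the data so that $\tau_\beta = -\tau^u$ at $x(\beta)$ and $\tau_\alpha = -\tau^s$ at $y(\alpha)$. This normalization is preserved by $\Gamma$ and $\Gamma'$.

Write $D_\beta$ as a graph $u = g(s)$ and regard $\tau_\beta$ as a function of $s$. The \emph{$K$-jet} of $\beta$ consists of the derivatives at $s=0$ of $g$ of orders $0,\dots,K$ and of $\tau_\beta$ of orders $1,\dots,K$. Jets of entry data are defined symmetrically.

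\begin{lemma} \label{lem:jets}
The map $\Gamma$ induces a smooth local diffeomorphism of the space of $K$-jets. Its eigenvalues at $\beta_*$, with multiplicity, are
\begin{equation} \label{exit-weights}
    \mu^a\lambda_j \quad (0 \leq |a| \leq K,\ 1 \leq j \leq d_u) \qquad \text{and} \qquad \mu^a \quad (1 \leq |a| \leq K).
\end{equation}
For every $\beta$ and all large $m$, the datum $\Gamma^m\beta$ is a graph over a fixed ball in $W^s$, and it converges there to $\beta_*$ in $C^\infty$. The same statements hold for $\Gamma'$, with stable and unstable exchanged.
\end{lemma}

\begin{proof}
Since $F$ preserves $W^u$, the jet of $\Gamma\beta$ is a smooth function of the jet of $\beta$, and conversely. Write $F(s,0) = (F_0(s),0)$, and let $B(s)$ be the $u$-derivative of the second component of $F$ at $(s,0)$. The linearization of $\Gamma$ at $\beta_*$ is
$$ \dot g \mapsto B^{-1} \cdot (\dot g \circ F_0), \qquad \dot\tau \mapsto \dot\tau \circ F_0 + (\text{terms linear in } \dot g). $$
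On Taylor polynomials this map is block triangular, and its diagonal blocks have the eigenvalues (\ref{exit-weights}).

Convergence of the disks is the $C^\infty$ inclination lemma. On the disk of $\Gamma^m\beta$, the map $F^k$, for $k \leq m$, is a composition of $k$ contractions with uniformly bounded derivatives. Its derivatives of each positive order are therefore exponentially small in $k$. This gives the convergence of $\sum_{k<m} r \circ F^k + \tau_\beta \circ F^m$.
\end{proof}

Apply Theorem \ref{th:Sternberg} to these two contractions. We obtain \emph{exit coordinates} $w(\beta)$, one for each entry of the list (\ref{exit-weights}), and \emph{entry coordinates} $w'(\alpha)$. If the jet of $\beta$ lies outside the chart, we define $w(\beta)$ by applying the inverse of the polynomial normal form $k$ times to $w(\Gamma^k\beta)$, for large $k$. We extend $w'$ in the same way.

\section{Asymptotic Series for Passage Times} \label{sec:series}

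We now expand $T_N$ in powers of the rates. The rates may be resonant and $DF(0)$ may have Jordan blocks. This generality is needed because nothing will be known in advance about the second system in Theorem \ref{th:flows}.

We use the elementary fact that if $\nu_i$ are distinct numbers with $|\nu_i| \geq \delta$, and $p_i$ are polynomials such that the finite sum $\sum_i p_i(m)\nu_i^m$ is $o(\delta^m)$, then every $p_i$ is zero.

\begin{proposition} \label{prop:series}
There are unique polynomials $P_\nu(N) = P_\nu(N;\alpha,\beta)$, for $\nu \in S$, such that for every $\delta \in (0,1)$,
\begin{equation} \label{series}
    T_N(\alpha,\beta) = \sum_{\nu \in S,\ |\nu| \geq \delta} P_\nu(N)\,\nu^N + o(\delta^N).
\end{equation}
Fix $\delta$ and take $K$ sufficiently large, depending only on $\delta$ and the rates. Then each $P_\nu$ with $|\nu| \geq \delta$ is a polynomial in $N$, $w'(\alpha)$, and $w(\beta)$, which has weight $\nu$ in $w'(\alpha)$ and weight $\nu$ in $w(\beta)$.
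\end{proposition}

\begin{proof}
Let $\theta < 1$ exceed the moduli of all the rates, and take $K$ with $\theta^{K+1} < \delta^4$. Put $l = \min(m,n)$. The disks of $\Gamma'^n\alpha$ and $\Gamma^m\beta$ meet at distance $O(\theta^l)$ from $0$. By Lemma \ref{lem:jets}, replacing both data by their Taylor polynomials of degree $K$ changes (\ref{middle}) by $O(\delta^{4l})$.

On polynomial data, $T_0$ is a smooth function of the coordinates $(w',w)$ near $(0,0)$. These coordinates are also $O(\theta^l)$, so we may replace this function by its Taylor polynomial of degree $K$. By (N1), we obtain a finite sum
\begin{equation} \label{two-variable}
    T_{m+n}(\alpha,\beta) = \sum_{\nu',\nu} Q_{\nu'\nu}(n,m)\,\nu'^n\nu^m + O(\delta^{4l}).
\end{equation}
Here $\nu',\nu \in S \cup \{1\}$, and $Q_{\nu'\nu}$ is a polynomial in $n$, $m$, $w'(\alpha)$, and $w(\beta)$, of weight $\nu'$ in $w'(\alpha)$ and weight $\nu$ in $w(\beta)$.

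The left side depends only on $m+n$. Compare the pairs $(m+1,n)$ and $(m,n+1)$, where $n = m+i$ and $i \geq 0$ is fixed. Apply the elementary fact first in $m$, grouping the terms by the product $\nu'\nu$, and then in $i$. Whenever $|\nu'\nu| \geq \delta^2$, we get
$$ \nu\, Q_{\nu'\nu}(n,m+1) = \nu'\, Q_{\nu'\nu}(n+1,m). $$
The terms of top degree show that $Q_{\nu'\nu} = 0$ unless $\nu' = \nu$. If $\nu'=\nu$, the identity says that $Q_{\nu\nu}$ is a polynomial in $m+n$. Also, $Q_{11} = T_0(\alpha_*,\beta_*) = 0$.

Taking $m = \lceil N/2 \rceil$ and $n = \lfloor N/2 \rfloor$ in (\ref{two-variable}) proves (\ref{series}). Uniqueness follows from the elementary fact.
\end{proof}

The next lemma shows that the function $\tau_\beta$ controls the coefficients of the purely stable products.

\begin{lemma} \label{lem:variation}
Let $\mathcal N$ be a finite set of nonzero multi-indices $a$ for which the numbers $\mu^a$ are distinct. Assume that $\mathcal N$ is invariant under the permutation $a \mapsto \bar a$ induced by complex conjugation. For every index $i$ occurring in $\mathcal N$, assume that $s_i$ exists and that $s_i(y(\alpha)) \neq 0$, and extend $s_i$ smoothly to a neighborhood of $0$.

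If the jet of $D_\beta$ is sufficiently close to that of $W^s$, then adding to $\tau_\beta$ a real linear combination $\psi$ of the functions $s^a - s^a(x(\beta))$ changes $\big(P_{\mu^a}(0)\big)_{a \in \mathcal N}$ by an arbitrary element of
$$ \mathcal V = \{ c \in \C^{\mathcal N} : c_{\bar a} = \overline{c_a} \}. $$
\end{lemma}

\begin{proof}
By (\ref{T-def}), the passage time changes by $\psi(F^N z)$. Thus the change in $P_{\mu^a}(0)$ is linear in $\psi$ and independent of $\tau_\beta$. By Proposition \ref{prop:series}, it depends continuously on a finite jet of $D_\beta$. Surjectivity is an open condition, so it is enough to take $D_\beta = W^s$.

In that case $z = y(\alpha)$. By (\ref{Koenigs}), the function $\psi = \sum c_a s^a$ changes $T_N$ by $\sum c_a\, s^a(y(\alpha))\,(\mu^a)^N$. This gives every element of $\mathcal V$.
\end{proof}

For an isolated rate, the coefficient factors, and one of the factors is a smooth coordinate.

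\begin{lemma} \label{lem:isolated}
If $\mu_i$ is isolated, then
\begin{equation} \label{factor}
    P_{\mu_i}(N;\alpha,\beta) = s_i(y(\alpha))\, A_i(\beta),
\end{equation}
where $A_i$ is a nonzero multiple of the exit coordinate of weight $\mu_i$. In particular, $A_i(\Gamma\beta) = \mu_i A_i(\beta)$. The conditions that $\mu_i$ is isolated and that $A_i(\beta) \neq 0$ persist under $C^\infty$-small changes of $F$, $r$, and $\beta$.
\end{lemma}

\begin{proof}
Since $\mu_i$ is isolated, there is exactly one monomial of weight $\mu_i$ in the entry coordinates, and exactly one in the exit coordinates. Each is a single coordinate, and is multiplied by $\mu_i$ under $\Gamma'$ or $\Gamma$. The proof of Proposition \ref{prop:series} then shows that $P_{\mu_i}$ is a constant times their product.

The function $\alpha \mapsto s_i(y(\alpha))$ is smooth on the space of jets and is multiplied by $\mu_i$ under $\Gamma'$. By (N2), it is a multiple of the entry coordinate of weight $\mu_i$. This proves (\ref{factor}). The constant is nonzero by Lemma \ref{lem:variation}.

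Only finitely many products of rates have modulus at least $|\mu_i|/2$, so being isolated is an open condition. Choose $L$ with $\theta^L < |\mu_i|$. The number $\mu_i$ is a simple eigenvalue of composition with $\Gamma$ on Taylor polynomials of degree $L$ at $\beta_*$. We can therefore choose an eigenvector $q$ that depends continuously on $(F,r)$. Up to a nonzero factor, $A_i = \lim_m \mu_i^{-m} q \circ \Gamma^m$, and the convergence is locally uniform in all the data. This proves the last statement.
\end{proof}

\section{Computing the Coefficients for Generic Systems} \label{sec:generic}

We now attach passage times to Anosov systems. We use the standard fact that their local stable and unstable leaves vary continuously, in the $C^\infty$ topology, with the point and with the system. We also use that, for a transitive system, the points homoclinic to a periodic orbit are dense in its invariant manifolds.

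Consider first a flow, and a point $p$ on a periodic orbit of least period $\ell$. Take a section $\Sigma$ through $p$. Let $F$ be the return map and let $\ell + r$ be the return time. For $x \in W^u$ and $y \in W^s$ in $\Sigma$, let $\hat x$ and $\hat y$ be the nearby points of their orbits on the strong unstable and strong stable leaves of $p$, respectively.

Define $\beta_x$ by projecting the strong stable leaf of $\hat x$ to $\Sigma$ along the flow; its function is the flow time from $\Sigma$ to that leaf. Define $\alpha_y$ by projecting the strong unstable leaf of $\hat y$; its function is the flow time from that leaf to $\Sigma$. These data are normalized, and $\Gamma\beta_x = \beta_{F^{-1}x}$.

The number $N\ell + T_N(\alpha_y,\beta_x)$ is the duration of the orbit segment that starts on the local strong unstable leaf of $\hat y$, makes $N$ turns near the periodic orbit, and ends on the local strong stable leaf of $\hat x$. A conjugacy $h$ preserves this description. We mark objects of the second system with a tilde, and write $\tilde x$ and $\tilde y$ for the points of its section corresponding to $h(x)$ and $h(y)$. For $x$ and $y$ near $p$, we conclude that
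\begin{equation} \label{matching}
    P_\nu(N;\alpha_y,\beta_x) = \tilde P_\nu(N;\tilde\alpha_{\tilde y},\tilde\beta_{\tilde x}) \qquad \text{for all } \nu,
\end{equation}
where a coefficient is zero if $\nu$ is not a product of the rates of its system.

\begin{remark}
Let $x$ and $y$ be homoclinic points. Consider the periodic orbit that follows the excursion of $y$, makes $N$ turns, follows the excursion of $x$, and makes $N'$ turns. As $N' \to \infty$, its period minus $(N+N')\ell$ tends to $T_N(\alpha_y,\beta_x)$ plus a constant. These orbits are the analogues of the orbits with two excursions in \cite{Osterman}.
\end{remark}

\begin{definition}
A non-resonant flow satisfies \emph{condition} (G) if the following holds for every periodic orbit, every $R \geq 1$, and every neighborhood $V$ of $p$ in $\Sigma$. There is a point $y \in V \cap W^s$ such that the functions
$$ B_a(x) = P_{\mu^a}(0;\alpha_y,\beta_x), \qquad 1 \leq |a| \leq R, $$
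on $V \cap W^u$ are algebraically independent over $\C$.
\end{definition}

\begin{proposition} \label{prop:G}
Let $X$ be non-resonant in $\Flows$ or in $\Flows_\vol$. For a residual set of positive functions $\varrho$, both $X/\varrho$ and its time reversal satisfy (G).
\end{proposition}

\begin{proof}
By symmetry, it is enough to consider $X/\varrho$. The map $F$ and the disks of $\alpha_y$ and $\beta_x$ do not depend on $\varrho$. There are countably many choices of the orbit and of $R$, and we may take $V$ from a countable base. Fix these choices.

In both spaces, the stable rates are multiplicatively independent. Hence all $s_i$ exist and the numbers $\mu^a$ are distinct. Choose a homoclinic point $y \in V \cap W^s$ with $s_i(y) \neq 0$ for every $i$. Lemma \ref{lem:variation} applies to $\mathcal N = \{a: 1 \leq |a| \leq R\}$ and $\beta_x$ for all $x$ sufficiently close to $p$.

Time for $X/\varrho$ is measured by integrating $\varrho$ along the orbits of $X$. Thus $T_N(\alpha_y,\beta_x)$ is an exponentially convergent sum of differences of orbit integrals of $\varrho$, and it is a continuous linear functional on $C^\infty(M)$. By (\ref{series}), each $P_\nu(0)$ is a limit of finite linear combinations of the $T_N$, with coefficients depending only on the rates. By the Banach--Steinhaus theorem, $B(x) = (B_a(x))_a \in \mathcal V$ is also linear and continuous in $\varrho$.

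Fix a degree, and let $n$ be the dimension of the space of polynomials on $\C^{\mathcal N}$ of at most this degree. Choose homoclinic points $x_1,\dots,x_n \in V \cap W^u$ close to $p$, such that the orbits of $y,x_1,\dots,x_n$ are distinct. These orbits accumulate only on the periodic orbit. We can therefore place a small flow box just after $x_l$ that meets their union in a single arc.

Changing $\varrho$ in this box adds an arbitrary germ vanishing at $x_l$ to $\tau_{\beta_{x_l}}$. It leaves unchanged the other data and the long passages from $\alpha_y$ to the $\beta_{x_j}$. By Lemma \ref{lem:variation}, the linear map
$$ \varrho \mapsto (B(x_1),\dots,B(x_n)) \in \mathcal V^n $$
is onto.

Evaluate the $n$ monomials of at most the chosen degree at these $n$ vectors. Since $\mathcal V$ is Zariski dense in $\C^{\mathcal N}$, the determinant of the resulting matrix is a nonzero polynomial on $\mathcal V^n$. It is therefore nonzero for an open and dense set of $\varrho$. For such $\varrho$, the functions $B_a$ satisfy no relation of the chosen degree. Intersecting over all degrees completes the proof.
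\end{proof}

Next, let $f$ be an Anosov diffeomorphism and let $p$ be a point of period $n$. We replace time by $\phi = \log \Jac(Df|E^u)$. This function is only H\"older on $M$, so we pass to the bundle of $d_u$-dimensional tangent planes.

Let $F$ be the lift of $f^n$ to this bundle near the hyperbolic fixed point $(p,E^u(p))$. Let $r(z,E)$ be $\log \Jac(Df^n|E)$ minus its value at the fixed point. The stable rates of $F$ are $\mu_i$ and $\mu_i\lambda_j$, and its unstable rates are $\lambda_j$. If $\mu_i$ is isolated for $f^n$, then it is isolated for $F$, and the function $s_i$ for $F$ is the pullback of the function $s_i$ on $W^s(p)$.

For $x \in W^u(p)$ and $y \in W^s(p)$ near $p$, define normalized data by
\begin{align*}
    D_{\beta_x} &= \{(z,E) : z \in W^s(x)\}, & \tau_{\beta_x} &= \text{const} + \sum_{k \geq 0} \big( \log\Jac(Df|Df^kE) - \phi(f^kx) \big), \\
    D_{\alpha_y} &= \{(z,E^u(z)) : z \in W^u(y)\}, & \tau_{\alpha_y} &= \text{const} + \sum_{k < 0} \big( \phi(f^kz) - \phi(f^ky) \big).
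\end{align*}
The second function is smooth along its leaf. To describe the first, let $j(z)$ be the Jacobian of $Df$ on $T_zM/E^s(z)$, and let $c(z,E)$ be the Jacobian of the projection of $E$ to this quotient. Since $\Jac(Df|E) = j(z)\,c(z,E)/c(fz,DfE)$, the sum telescopes to
\begin{equation} \label{density}
    \tau_{\beta_x}(z,E) = \text{const} + \log c(z,E) + \sum_{k \geq 0} \log \frac{j(f^kz)}{j(f^kx)}.
\end{equation}
Thus $\tau_{\beta_x}$ is smooth. Moreover, $e^{\tau_{\beta_x}}$ is obtained by evaluating on $E$ a smooth density $\omega_x$ on the normal bundle of $W^s(x)$, and $\omega_x$ is a constant multiple of $f^*\omega_{fx}$.

Put $x' = f^{-nN}x$, and let $z$ be the local intersection of $W^u(y)$ and $W^s(x')$. The definitions give
$$ T_N(\alpha_y,\beta_x) = \sum_{k \in \Z} \big( \phi(f^kz) - \phi(f^kx') - \phi(f^ky) + \phi(f^kp) \big). $$
This sum vanishes if $\phi$ is replaced by a H\"older coboundary. If a conjugacy $h$ preserves multipliers, then $\phi - \tilde\phi \circ h$ is such a coboundary by the Liv\v{s}ic theorem. Hence (\ref{matching}) holds in this setting too, with $\tilde x = h(x)$ and $\tilde y = h(y)$.

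\begin{proposition} \label{prop:open-dense}
In $\Diffs$ and in $\Diffs_\vol$, the following condition is open and dense among diffeomorphisms with $d_s \geq 2$. There is a periodic point at which every stable rate $\mu_i$ is isolated and $A_i(\beta_x) \neq 0$ for some $x$.
\end{proposition}

\begin{proof}
Openness follows from Lemma \ref{lem:isolated}. For density, first perturb $f$ so that the rates at some periodic point $p$ are non-resonant in the sense of Definition \ref{def:nonres}. Since $d_s \geq 2$, the stable rates are then isolated in both cases. By openness, we can treat one index $i$ at a time.

Choose a homoclinic point $x \in W^u(p)$ close to $p$. In Lemma \ref{lem:variation}, extend $s_i$ as a function of the base point alone. We obtain a function $\psi$ on $W^s(x)$, vanishing at $x$, whose addition to $\tau_{\beta_x}$ changes $A_i(\beta_x)$.

Take coordinates $(\xi,\eta)$ centered at $x$ in which the volume is standard and the local stable leaf is $\{\eta=0\}$. Write $\omega_x = e^{v(\xi)}|d\eta|$. By integrating in $\xi_1$, we find a vector field $U(\xi)$ with
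$$ U(0) = 0, \qquad U \cdot \nabla v - \dv U = \psi. $$
The field $Z = \big(U(\xi),\, -(\dv U)\eta/d_u\big)$ is divergence-free, vanishes at $x$, and is tangent to the leaf. By cutting off a primitive of its contraction with the volume form, we can make it supported in a small ball, divergence-free, and unchanged near $x$. Choose this ball to miss the orbit of $p$ and the rest of the orbit of $x$.

Let $Z^t$ be its flow, and replace $f$ by $f \circ Z^t$. The germ of the stable leaf at $x$ is unchanged, as is the map near $p$ and near the strictly backward orbit of $x$. By (\ref{density}), the density $\omega_x$ is replaced by a constant multiple of $(Z^t)^*\omega_x$. The derivative of its logarithm at $t=0$ is $\psi$, up to a constant. Hence $A_i(\beta_x)$ has nonzero derivative at $t=0$, and it is nonzero for small $t \neq 0$.
\end{proof}

\section{Propagating Smoothness from One Leaf} \label{sec:propagate}

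The coefficients above give information only on the leaves of a periodic point. In this section, we show that this is enough. A derivative of sufficiently high order is contracted by the conjugacy equation, as in de la Llave's bootstrap \cite{dlL}. We control the terms of lower order by interpolation, using only the uniform continuity of the conjugacy.

\begin{proposition} \label{prop:propagate}
Let $h$ be a conjugacy between two transitive Anosov flows or diffeomorphisms. Suppose that $h$ is $C^\infty$ near a periodic point $p$ along its strong unstable leaf. Then $h$ is uniformly $C^\infty$ along all strong unstable leaves. The same holds for strong stable leaves.
\end{proposition}

\begin{proof}
Let $f$ and $g$ be the maps of the two systems at a large multiple of the period of $p$. Then $f(p)=p$ and $\|Df^{-1}|E^u\| \leq \theta < 1$ everywhere. Embed the second manifold in a Euclidean space, and extend $g$ to a smooth map of that space with bounded derivatives. Let $W$ be the strong unstable leaf of $p$, with its induced complete metric. Iterating
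\begin{equation} \label{conj-eq}
    h = g \circ h \circ f^{-1}
\end{equation}
shows that $h$ is smooth on all of $W$.

For $z \in W$, let $\|D^kh(z)\|$ be the maximum of $|(h \circ \gamma)^{(k)}(0)|$ over unit speed geodesics $\gamma$ of $W$ with $\gamma(0) = z$. By polarization, this is comparable to the norm of the $k$th derivative of $h \circ \exp_z$ at $0$.

Fix $n$ so large that $\|Dg\|\theta^n \leq 1/4$. For $\rho \geq (1-\theta)^{-1}$, let $W(\rho)$ be the closed ball of radius $\rho$ about $p$ in $W$, and put
$$ Q = \max_{W(\rho)} \|D^nh\|, \qquad M_k = \max_{W(\theta\rho)} \|D^kh\| \quad (1 \leq k < n). $$
These numbers are finite. We bound $Q$ independently of $\rho$. All constants below are independent of $\rho$.

The map $f^{-1}$ sends $W(\rho)$ into $W(\theta\rho)$, and its derivatives in leafwise exponential charts are uniformly bounded. Differentiating (\ref{conj-eq}) $n$ times along a geodesic gives
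\begin{equation} \label{top-order}
    Q \leq \tfrac14 Q + C \sum M_{k_1} \cdots M_{k_j},
\end{equation}
where the sum is over $j \geq 1$ and $1 \leq k_i < n$ with $k_1 + \dots + k_j \leq n$.

Let $\omega$ be a modulus of continuity of $h$. A geodesic of length at most $1$ starting in $W(\theta\rho)$ stays in $W(\rho)$. Taylor's formula along such geodesics, and the equivalence of norms on polynomials of degree less than $n$, give
$$ M_k \leq C\big( \omega(t)\,t^{-k} + Q\,t^{n-k} \big), \qquad 0 < t \leq 1. $$
Fix $\varepsilon \in (0,1)$. If $Q \geq 1$, we may take $t = \varepsilon Q^{-1/n}$, so that
$$ M_k \leq C Q^{k/n} \big( \omega(\varepsilon Q^{-1/n})\,\varepsilon^{-k}+\varepsilon^{n-k} \big). $$
There is thus a number $Q_0(\varepsilon) \geq 1$ such that $M_k \leq 2C\varepsilon Q^{k/n}$ whenever $Q \geq Q_0(\varepsilon)$. In that case, the last term of (\ref{top-order}) is at most $C'\varepsilon Q$. Choosing $\varepsilon$ with $C'\varepsilon \leq 1/4$ gives $Q \leq Q/2$, a contradiction. Hence $Q < Q_0(\varepsilon)$ for every $\rho$.

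Since $n$ can be arbitrarily large, all derivatives of $h$ are bounded on $W$. They are then bounded on the union of the images of $W$ over one period, which is dense by transitivity. Every local unstable leaf is a $C^\infty$ limit of local leaves in this union. The Arzel\`a--Ascoli theorem gives the same bounds on every leaf. For stable leaves, reverse time.
\end{proof}

\section{Recovering the Smooth Structure from the Periodic Data} \label{sec:recover}

We use three known facts about a conjugacy $h$ between transitive Anosov systems.
\begin{enumerate}[label=(F\arabic*)]
    \item If $h$ is uniformly $C^\infty$ along the strong stable and strong unstable leaves, then $h$ is $C^\infty$. This is Journ\'e's lemma \cite{Journe}. For flows, it is applied to the strong stable and weak unstable foliations.
    \item If $d_s = 1$ and corresponding stable multipliers always have the same modulus, then $h$ and $h^{-1}$ are uniformly $C^\infty$ along the strong stable leaves. Indeed, $h$ preserves the SRB measures of the reversed systems, whose conditional measures on these curves have smooth positive densities \cite{dlL}.
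    \item For flows, if $\prod_i |\mu_i| \leq \prod_i |\tilde\mu_i|$ for every pair of corresponding periodic orbits, then equality holds for every pair.
\end{enumerate}
We recall the proof of (F3). Let $\phi^s$ and $\tilde\phi^s$ be the infinitesimal logarithmic stable Jacobians, transported to the same manifold by the H\"older map $h$. Both have pressure zero \cite{BR}. Periodic measures are dense \cite{Sigmund}, so $\int \phi^s\,dm \leq \int \tilde\phi^s\,dm$ for every invariant measure $m$. The equilibrium state of $\phi^s$ is therefore also an equilibrium state of $\tilde\phi^s$. H\"older functions with the same pressure and the same equilibrium state have the same integrals over periodic orbits \cite[Chapter 7]{FH}.

\begin{lemma} \label{lem:smooth}
Let $h$ be a conjugacy between transitive Anosov flows, or a conjugacy between transitive Anosov diffeomorphisms that preserves multipliers. Suppose that, at some periodic point $p$, each stable rate $\mu_i$ satisfies the following conditions:
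\begin{enumerate}[label=(\alph*)]
    \item It is isolated at $p$, and it is also an isolated stable rate at $h(p)$.
    \item $A_i(\beta_x) \neq 0$ for some $x$.
\end{enumerate}
Then $h$ and $h^{-1}$ are uniformly $C^\infty$ along the strong stable leaves.
\end{lemma}

\begin{proof}
The two stable dimensions agree by invariance of domain. Number the rates so that $\tilde\mu_i = \mu_i$. Since $A_i(\Gamma\beta) = \mu_iA_i(\beta)$, the point $x$ in (b) can be taken arbitrarily close to $p$. Equations (\ref{factor}) and (\ref{matching}) give
$$ s_i(y)\,A_i(\beta_x) = \tilde s_i(\tilde y)\,\tilde A_i(\tilde\beta_{\tilde x}) $$
for all $y \in W^s$ near $p$. Hence $\tilde s_i(\tilde y) = c_i\, s_i(y)$ with $c_i \neq 0$.

The map $y \mapsto \tilde y$ is thus linear and invertible in smooth charts. For flows, the projections of the strong stable leaves to the sections are diffeomorphisms. In either setting, $h$ restricts to a diffeomorphism between the local strong stable leaves of $p$ and $h(p)$. Apply Proposition \ref{prop:propagate} to $h$ and $h^{-1}$.
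\end{proof}

For flows, it remains to recover the multipliers. The series tells us at first only that each rate of the first flow is a product of rates of the second. For example, a stable rate could a priori be a power of an unstable one. We exclude such coincidences by counting algebraically independent functions.

\begin{proposition} \label{prop:rates}
Let $X$ be non-resonant in $\Flows$ or $\Flows_\vol$, and suppose that $X$ and its time reversal satisfy (G). Let $X$ be conjugate to an Anosov flow $Y$, which in the second case is assumed to preserve a smooth volume. Then corresponding periodic orbits satisfy
$$ \prod_i|\mu_i| = \prod_i|\tilde\mu_i|. $$
Except in the volume-preserving case with $d_s=1$, they have the same stable rates, and these rates are isolated for both flows.
\end{proposition}

\begin{proof}
Fix a periodic orbit, and put $d = d_s + d_u$. Write $\tilde\nu$ for the list of the $d$ rates of $Y$. Let $\one_s$ and $\one_u$ be the multi-indices with entries $1$ in the stable and unstable positions, respectively, and $0$ elsewhere.

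By (G) for both directions of time, every rate of $X$ has a nonzero coefficient. By (\ref{matching}), it is therefore a product of rates of $Y$. In particular, there are nonzero multi-indices $k_i$ with nonnegative entries such that
$$ \mu_i = \tilde\nu^{k_i}, \qquad 1 \leq i \leq d_s. $$

For $X$ non-resonant in $\Flows$, the rates of $X$ generate a multiplicative group of rank $d$. The $d$ rates of $Y$ generate a group containing it, so they satisfy no relation. Every representation in terms of $\tilde\nu$ is then unique.

In the volume-preserving case, the group generated by the rates of $X$ has rank $d-1$, and $2(\one_s - \one_u)$ is a relation among the rates of $Y$. Every relation among the latter is therefore a multiple of $\one_s - \one_u$. It follows that a representation $k$ is unique unless $k \geq \one_s$ or $k \geq \one_u$.

For $I \subseteq \{1,\dots,d_s\}$, let $Z_I$ be the union of the supports of the $k_i$ with $i \in I$. We claim the following:
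\begin{quote}
If every product of the $\mu_i$, $i \in I$, has a unique representation in terms of $\tilde\nu$, then $Z_I$ contains at least $|I|$ stable positions.
\end{quote}
Let $c$ be the number of stable positions in $Z_I$. Given $R$, choose $y$ as in (G), in a neighborhood where (\ref{matching}) holds. Consider the functions $B_a$ with $a$ supported in $I$ and $1 \leq |a| \leq R$. There are $\binom{R+|I|}{|I|} - 1$ of them, and they are algebraically independent.

Apply Proposition \ref{prop:series} to $Y$, with one value of $K$ that serves for all these $a$. By (\ref{matching}), each $B_a(x)$ is a polynomial of weight $\mu^a$ in the exit coordinates of $\tilde\beta_{\tilde x}$. Each monomial of this polynomial gives a representation of $\mu^a$, which must be $\sum_i a_ik_i$.

By (\ref{exit-weights}), an exit coordinate is labeled by a stable multi-index $a'$ and at most one unstable index. If it occurs in such a monomial, then $a'$ is supported in $Z_I$ and $|a'| \leq R\max_i|k_i|$. Thus only $O(R^c)$ exit coordinates occur. The number of algebraically independent polynomials in these coordinates cannot exceed the number of coordinates. Letting $R \to \infty$ gives $c \geq |I|$, as claimed.

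Put $k = \sum_i k_i$, and apply the claim with $I = \{1,\dots,d_s\}$. In the first case, it gives $k \geq \one_s$. In the volume-preserving case, it gives $k \geq \one_s$ or $k \geq \one_u$: if both failed, all the relevant representations would be unique, and the claim would be contradicted. In that case we also have $|\tilde\nu^{\one_s}| = |\tilde\nu^{\one_u}|$. Since every rate has modulus less than $1$, we obtain in both cases
$$ \prod_i |\mu_i| = |\tilde\nu^k| \leq \prod_i |\tilde\mu_i|. $$
This holds for every periodic orbit, so it is an equality by (F3). Consequently $k = \one_s$, or else we are in the volume-preserving case and $k = \one_u$.

Suppose that $k = \one_u$ and $d_s \geq 2$. Then the support of $k_1$ is a proper subset of the unstable positions. All powers of $\mu_1$ have unique representations, and this contradicts the claim for $I = \{1\}$.

Outside the excluded case, we therefore have $k = \one_s$. The $d_s$ nonzero multi-indices $k_i$ must then be the $d_s$ stable unit vectors, so the stable rates agree. They are isolated for both flows by the description of the relations given above.
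\end{proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem \ref{th:flows}]
Suppose that a non-resonant flow and its time reversal satisfy (G), and let $h$ be a conjugacy as in the theorem. In the volume-preserving case with $d_s=1$, Proposition \ref{prop:rates} and (F2) show that $h$ and $h^{-1}$ are uniformly smooth along strong stable leaves. In all other cases, Proposition \ref{prop:rates} gives condition (a) of Lemma \ref{lem:smooth}, and (G) gives condition (b). We reach the same conclusion.

Reversing time gives smoothness along strong unstable leaves. By (F1), $h$ is a $C^\infty$ diffeomorphism. Time changes do not affect multipliers, so Proposition \ref{prop:G} proves the last statement of the theorem.

To deduce the first two statements, let $\mathcal B$ be $\Flows$ or $\Flows_\vol$, and let $\mathcal R \subseteq \mathcal B$ be the set of flows with the asserted property. Its complement is the projection of the set of triples $(X,Y,h)$ in which $h$ is a conjugacy that is not a smooth diffeomorphism. Here $Y$ ranges over the admissible Anosov vector fields on countably many closed manifolds. This set of triples is Borel, because the smooth diffeomorphisms form a Borel subset of the homeomorphisms. The complement of $\mathcal R$ is therefore analytic, and $\mathcal R$ has the Baire property \cite[Theorem 21.6]{Kechris}.

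Let $\mathcal P$ be the space of positive smooth functions. We have shown that
$$ \{ (X,\varrho) \in \mathcal B \times \mathcal P : X/\varrho \in \mathcal R \} $$
has a residual section over every non-resonant $X$. By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kechris}, this set is residual. The homeomorphism $(X,\varrho) \mapsto (X/\varrho,\varrho)$ carries it to $\mathcal R \times \mathcal P$. Hence $\mathcal R$ is residual.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:diffeos}]
If $d_s \geq 2$, require $f$ to satisfy the condition of Proposition \ref{prop:open-dense}. If $d_u \geq 2$, require the same of $f^{-1}$. This defines an open and dense set.

Let $h$ preserve multipliers. If $d_s \geq 2$, then both hypotheses of Lemma \ref{lem:smooth} hold. If $d_s = 1$, then (F2) applies. In either case, $h$ and $h^{-1}$ are uniformly smooth along stable leaves. The same argument for $f^{-1}$ treats unstable leaves, and (F1) completes the proof.
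\end{proof}

\section{Conclusion and Possible Generalizations} \label{sec:conclusion}

Theorem \ref{th:flows} gives a residual set, whereas Theorem \ref{th:diffeos} gives an open and dense one. The difference comes from Proposition \ref{prop:rates}. Since the second flow is arbitrary, we use non-resonance and algebraic independence at all orders and at all periodic orbits.

If the two flows are close, one periodic orbit is enough. Consider the flows that have a periodic orbit whose rates are all isolated and all have nonzero coefficients. By Lemma \ref{lem:isolated} and Proposition \ref{prop:G}, these form an open and dense subset of $\Flows$, and of the part of $\Flows_\vol$ where $d_s,d_u \geq 2$.

Let $X_1$ and $X_2$ be close to such a flow, and let $h$ be a conjugacy between them that matches the continuations of this orbit. By (\ref{matching}), each rate of $X_1$ is a product of rates of $X_2$. The only such product close to it is the corresponding rate of $X_2$. Lemma \ref{lem:smooth}, applied in both directions of time, and (F1) show that $h$ is a $C^\infty$ diffeomorphism. We expect that closeness of the second flow is unnecessary.

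\begin{conjecture}
The residual sets in Theorem \ref{th:flows} can be replaced by open and dense sets.
\end{conjecture}

Our theorems do not cover symplectic diffeomorphisms of dimension greater than two. For these, every stable rate is also an unstable rate, so no rate is isolated. Proposition \ref{prop:series} still applies, and we expect the resonant terms $N\mu_i^N$ to take over the role of (\ref{factor}).

\begin{conjecture}
The conclusion of Theorem \ref{th:diffeos} holds for an open and dense set of symplectic Anosov diffeomorphisms in every dimension.
\end{conjecture}

\end{document}
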